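```latex
\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\CC}{\mathbb{C}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}\newcommand{\HH}{\mathbb{H}}
\newcommand{\cOO}{{\mathcal O}}\newcommand{\cFF}{{\mathcal F}}
\newcommand{\cAA}{{\mathcal A}}
\newcommand{\SL}{{\rm SL}}\newcommand{\GL}{{\rm GL}}\newcommand{\PSL}{{\rm PSL}}
\newcommand{\tr}{\mathop{\rm tr}}\newcommand{\id}{{\rm id}}
\newcommand{\area}{\mathop{\rm area}}\newcommand{\Tol}{{\rm Tol}}
\newcommand{\dd}{{\rm d}}\newcommand{\ol}{\overline}
\renewcommand{\Re}{\mathop{\rm Re}}\renewcommand{\Im}{\mathop{\rm Im}}
\newcommand{\pf}{\par{\bf Proof:} }
\newcommand{\epf}{\hspace*{\fill}$\Box$\par}
\newtheorem{Defi}{Definition}[section]
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Thm}[Defi]{Theorem}
\newtheorem{exa}[Defi]{Example}

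\begin{document}
\title{Veech groups, Galois conjugates, and critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that Hodge theory constrains every Veech group with a hyperbolic
element, whether or not it is a lattice, in a way that is independent of the
genus. If $\sigma$ is a non-real embedding of the trace field, the sum of
$|\sigma(\tr\gamma)/\tr\gamma|^2$ over the hyperbolic conjugacy classes of any
finitely generated subgroup converges. If $\sigma$ is real, we construct an
approximate modular embedding. We deduce that over every real number field
other than $\QQ$ there are convex cocompact Fuchsian groups which satisfy the
classical restrictions on Veech groups, but have no subgroup of finite index
in any Veech group. We also bound the Lyapunov exponents of non-real
conjugates in terms of entropy.
\end{abstract}
\maketitle

\section*{Introduction}

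Let $X$ be a compact Riemann surface and $\omega\neq0$ a holomorphic $1$-form
on it. The derivatives of the orientation preserving affine maps of
$(X,\omega)$ form a Fuchsian group $\Gamma\subset\SL_2(\RR)$, the {\em Veech
group}. The field $K$ generated by the traces of its elements is the {\em
trace field}. If $\Gamma$ is a lattice, then $\Gamma\backslash\HH$ is a {\em
Teichm\"uller curve}. A basic problem is to decide which Fuchsian groups arise
in this way (\cite{HMSZ06}). Bouw and M\"oller (\cite{BoMo10}) realized all
triangle groups $\Delta(m,n,\infty)$, up to commensurability. Hubert and
Schmidt (\cite{HuSc04}) and McMullen (\cite{McM03b}) found Veech groups which
are not finitely generated.

Suppose that $\Gamma$ contains a hyperbolic element. The classical restrictions
on $\Gamma$ are the following. It is not cocompact (\cite{Ve89}). It is
conjugate to a subgroup of $\SL_2(K)$ with integral traces, and the trace of
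each hyperbolic element generates $K$ (\cite{KeSm00}, \cite{McM03b}). The
leading eigenvalue of a hyperbolic element dominates its Galois conjugates
(\cite{Fr85}). If $\Gamma$ also contains a parabolic element, then $K$ is
totally real (\cite{HuLa06}). The further restrictions of Smillie and Weiss
(\cite{SmWe08}) are finiteness properties, which finitely generated groups
have automatically. For lattices there is a much stronger condition, due to
M\"oller (\cite{Mo06}): $\Gamma$ has a {\em modular embedding} in the sense of
Cohen and Wolfart (\cite{CoWo90}). This means that $K$ is totally real, and
that for every embedding $\sigma$ of $K$ there is a holomorphic map
$f_\sigma$ from $\HH$ to the upper or lower half plane with
$f_\sigma(\gamma\tau)=\gamma^\sigma f_\sigma(\tau)$. The proof uses Deligne's
semisimplicity theorem, and so needs a base of finite area.

In this paper we find what takes the place of the modular embedding when the
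area is infinite. To our knowledge these are the first restrictions on
finitely generated subgroups of Veech groups, other than lattices, that go
beyond the list above. We write $\delta(\Lambda)$ for the critical exponent of
a discrete group $\Lambda$. The first result concerns non-real embeddings.

{\bf Theorem \ref{growth} and Corollary \ref{traces}:} {\em Suppose that
$\sigma(K)\not\subset\RR$. Then
\[
\sum_{\gamma\in\Gamma,\ \|\gamma\|\leq R}\|\gamma^\sigma\|^2=O(R^2).
\]
For every finitely generated subgroup $\Lambda\subset\Gamma$ we have
\[
\sum_{[\gamma]}\left|\frac{\sigma(\tr\gamma)}{\tr\gamma}\right|^2<\infty,
\]
where the sum is over the hyperbolic conjugacy classes of $\Lambda$.}

Fried's theorem says that each term of the last series is less than one. The
first estimate, applied to the powers of a parabolic element, is the theorem of
Hubert and Lanneau. It also shows that $\delta(\Lambda)\leq2/3$ whenever
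$\Lambda^\sigma$ is a Kleinian group (Corollary \ref{kleinian}). At the level
of variations of Hodge structure the convergence condition is sharp
(Proposition \ref{converse}).

For real embeddings these estimates are false, as Teichm\"uller curves show.
Instead we construct a canonical equivariant map, and bound its failure to be
holomorphic.

{\bf Theorem \ref{approx} and Corollary \ref{stable}:} {\em Suppose that
$\sigma(K)\subset\RR$. There is a $1$-Lipschitz map $f_\sigma$ from $\HH$ to
the upper or lower half plane with
$f_\sigma(\gamma\tau)=\gamma^\sigma f_\sigma(\tau)$ and
$|\bar\partial f_\sigma|<1/2$, such that
\[
2\int|\bar\partial f_\sigma|^2\psi^2\,\dd A\leq\int|\nabla\psi|^2\,\dd A
\]
for every compactly supported Lipschitz function $\psi$ on
$\Gamma\backslash\HH$.}

For a lattice one may let $\psi$ tend to $1$, and one recovers the modular
embedding. If $\delta=\delta(\Gamma)\geq1/2$, the infimum of the right hand
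side over $\psi$ of norm one is $\delta(1-\delta)$. This leads to a gap theorem.

{\bf Theorem \ref{gap}:} {\em Let $\Gamma_0\subset\SL_2(K)$ be a lattice in
$\SL_2(\RR)$ without a modular embedding. There is an $\epsilon>0$ such that no
subgroup $\Lambda\subset\Gamma_0$ with $\delta(\Lambda)>1-\epsilon$ lies in a
Veech group with trace field $K$.}

Solan (\cite{So24}) has proved a gap below $1$ for the critical exponents of
non-lattice Veech groups in a fixed genus. Our constant depends on $\Gamma_0$,
but not on the genus.

Fried's problem asks whether the classical restrictions characterize
pseudo-Anosov stretch factors, up to powers (see \cite{RaZe26} for a recent
account). Our main application is that the corresponding statement for groups
fails over every field except $\QQ$, even for very thin groups. We write
$r(\gamma)$ for the spectral radius.

{\bf Theorem \ref{notveech}:} {\em Let $K\neq\QQ$ be a real number field and
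$\epsilon>0$. There are a convex cocompact Fuchsian group
$\Lambda\subset\SL_2(\cOO_K)$ with $\delta(\Lambda)<\epsilon$ and a
$\theta<1$ such that $r(\gamma^\sigma)\leq r(\gamma)^\theta$ for all
$\gamma\in\Lambda$ and $\sigma\neq\id$, but no subgroup of finite index in
$\Lambda$ is conjugate to a subgroup of a Veech group.}

An explicit example is generated by the rotations of order two about $i$,
$i+t$ and $i+2t$, where $t=20+2\sqrt[3]{2}$.

Finally we turn to Lyapunov exponents. On a Teichm\"uller curve the exponents
of the Galois conjugates are normalized degrees of line bundles
(\cite{BoMo10}). For a non-real conjugate we prove in Theorem \ref{entropy}
that exponent and entropy add up to at most $1$, for every compactly supported
ergodic measure.

All our conditions are necessary ones. We do not prove that they suffice for
a group to lie in a Veech group. Nor do we decide whether a full Veech group
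can be cyclic hyperbolic, or non-elementary and of the second kind.

The proofs start from the variational formulas for the Hodge norm, which were
brought into this subject by Kontsevich and Forni (\cite{Fo02},
\cite{FMZ14}). The use of subharmonic functions to study flat subbundles goes
back to Griffiths and Schmid. Filip (\cite{Fi16}) adapted it to finite
$\SL_2(\RR)$-invariant measures. Our observation is that the {\em inverse} Hodge
metric on the subbundles in question, or its volume form, is positive and
superharmonic. This gives information without any finite invariant measure.

\section{Veech groups and the Hodge norm}\label{hodge}

Let $(X,\omega)$ be a translation surface whose Veech group $\Gamma$ contains
a hyperbolic element. (Quadratic differentials are covered by passing to the
orientation double cover.) An affine map $\varphi$ acts on cohomology by
$\varphi_*=(\varphi^{-1})^*$. Put
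\[
\iota:\RR^2\to H^1(X,\RR),\qquad \iota(w_1,w_2)=w_1\Im\omega-w_2\Re\omega,
\]
and let $V$ be the image. If $\varphi$ has derivative $\gamma$, then
$\varphi_*\circ\iota=\iota\circ\gamma$. We need the following standard facts
(\cite{KeSm00}, \cite{McM03a}, \cite{McM03b}). If $\gamma$ is hyperbolic, then
\begin{equation}\label{standard}
K=\QQ(\tr\gamma)\qquad\text{and}\qquad
V=\ker(\varphi_*+\varphi_*^{-1}-\tr\gamma).
\end{equation}
In particular $V$ is defined over $K$. After applying an element of
$\GL_2^+(\RR)$ we may suppose that $\iota(K^2)\subset H^1(X,K)$. We then call
$(X,\omega)$ {\em normalized}. In this case $\Gamma\subset\SL_2(K)$, and the
area $a$ of $(X,\omega)$ lies in $K$.

\begin{Lemma}\label{normalize}
If $\Gamma\cap\SL_2(K)$ is non-elementary, then a positive real multiple of
$\omega$ is normalized.
\end{Lemma}
\pf The linear maps $\RR^2\to V$ which are equivariant for
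$\Gamma\cap\SL_2(K)$ are the solutions of linear equations over $K$. By
Schur's Lemma they are the multiples of $\iota$. Hence some non-zero multiple
of $\iota$ is defined over $K$. \epf

From now on $(X,\omega)$ is normalized. For an embedding $\sigma:K\to\CC$ let
$\iota_\sigma:\CC^2\to H^1(X,\CC)$ be the conjugate of $\iota$, and let
$V_\sigma$ be its image. Then
$\varphi_*\circ\iota_\sigma=\iota_\sigma\circ\gamma^\sigma$. We use the
Hermitian form $Q(v,v')=-i\int_Xv\wedge\ol{v'}$, and write $Q(v)=Q(v,v)$.

\begin{Lemma}\label{isotropic}
\begin{itemize}
\item[(a)] If $\sigma\neq\id$, then $V_\sigma$ is orthogonal to $V$ for the
cup product.
\item[(b)] If $\sigma$ is not real, then $Q$ vanishes on $V_\sigma$.
\item[(c)] If $\sigma$ is real, then $Q(\iota_\sigma(z,1))=2\sigma(a)\Im z$.
\end{itemize}
\end{Lemma}
\pf Choose $\varphi$ as in (\ref{standard}). The operator
$\varphi_*+\varphi_*^{-1}$ is self-adjoint for the cup product. If
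$\sigma\neq\id$ it acts on $V$ and $V_\sigma$ by different scalars, which
gives (a). If $\sigma$ is not real, neither is $\sigma(\tr\gamma)$. So the
eigenvalues $\mu^{\pm1}$ of $\gamma^\sigma$ are not real and not of modulus
one, and none of the products $\mu^{\pm1}\bar\mu^{\pm1}$ equals $1$. As
$\varphi_*$ preserves $Q$, this gives (b). Part (c) is a direct computation.
\epf

For $\tau\in\HH$ let $X_\tau$ be the surface $X$ with the complex structure
for which $\Re\omega-\bar\tau\Im\omega$ is holomorphic. This parametrizes the
Teichm\"uller disc antiholomorphically, so the Lagrangian subspace
$E_\tau=H^{0,1}(X_\tau)$ depends holomorphically on $\tau$. The form $Q$ is
positive on $E_\tau$ and negative on its orthogonal complement $\ol{E}_\tau$.
Changing the sign of $Q$ on $\ol E_\tau$ gives the {\em Hodge norm}
$\|\cdot\|_\tau$. An affine map with derivative $\gamma$ is an isomorphism
$X_\tau\to X_{\gamma\tau}$.

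Define positive Hermitian $2\times2$ matrices $G$, $Y$ and a function $h$ by
\[
w^*G(\tau)w=\|\iota_\sigma w\|^2_\tau,\qquad Y=G^{-1},\qquad
h=\tfrac12\log\det G.
\]
They depend on $\sigma$, and for $\gamma\in\Gamma$ they satisfy
\begin{equation}\label{equiv}
Y(\gamma\tau)=\gamma^\sigma\,Y(\tau)\,(\gamma^\sigma)^*,\qquad
h(\gamma\tau)=h(\tau).
\end{equation}

Hyperbolic metrics have curvature $-1$. For matrices $\|\cdot\|$ is the
Hilbert--Schmidt norm, so that $\|\gamma\|^2=2\cosh d(i,\gamma i)$. The
critical exponent $\delta(\Lambda)$ is the abscissa of convergence of
$\sum_{\gamma\in\Lambda}\|\gamma\|^{-2s}$.

Fix $\tau_0$, and identify $\HH$ with the unit disc by a coordinate $\zeta$
vanishing at $\tau_0$. Write $\partial=\partial/\partial\zeta$. At $\tau_0$ we
have $\Delta=\partial\bar\partial$ and $|\nabla h|=|\partial h|$. Put
$E=E_{\tau_0}$. Then $E_\tau$ is the graph of a strict contraction
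$Z(\zeta):E\to\ol E$, holomorphic in $\zeta$. Its derivative
$\Theta=Z'(0)$ is the Kodaira--Spencer map. It has operator norm at most $1$,
by the Schwarz Lemma. Write $\iota_\sigma=(A,B)$ according to the
decomposition $E\oplus\ol E$. The following formulas are well-known (compare
\cite{Fo02}, \cite{FMZ14}).

\begin{Lemma}\label{variation}
At $\tau_0$ we have
\[
G=A^*A+B^*B,\qquad \partial G=-2B^*\Theta A,\qquad
\Delta G=2(A^*\Theta^*\Theta A+B^*\Theta\Theta^*B).
\]
If the basis of $\CC^2$ is changed so that $G(\tau_0)=1$, then at $\tau_0$
\[
\Delta Y=-\Delta G+\partial G(\partial G)^*+(\partial G)^*\partial G,\qquad
\partial h=\tfrac12\tr\partial G,\qquad
\Delta h=\tfrac12\left(\tr\Delta G-\|\partial G\|^2\right).
\]
\end{Lemma}
\pf The space $\ol E_\tau$ consists of the vectors $(Z^*y',y')$. The component
in $\ol E_\tau$ of a vector $v=(x,y)$ is given by $(1-ZZ^*)y'=y-Zx$. Therefore
\[
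\|v\|_\tau^2=Q(v)+2\langle(1-ZZ^*)^{-1}(y-Zx),\,y-Zx\rangle
=Q(v)+2|y-Zx|^2+2|Z^*y|^2+O(|\zeta|^3).
\]
This gives the first three formulas. The others follow by differentiating
$G^{-1}$ and $\log\det G$. \epf

\section{Non-real conjugates}\label{nonreal}

In this section $\sigma(K)\not\subset\RR$. We regard hyperbolic $3$-space
$\HH^3$ as the set of positive Hermitian matrices $P$ of determinant one, with
the metric $\frac12\tr\big((P^{-1}\dd P)^2\big)$. By (\ref{equiv}), the map
$f_\sigma=Y/\sqrt{\det Y}$ from $\HH$ to $\HH^3$ is equivariant.

\begin{Prop}\label{super}
The matrix $\Delta Y$ is negative semidefinite. The map $f_\sigma$ is
$1$-Lipschitz, and $\Delta h\geq|\nabla h|^2+\|\dd f_\sigma\|^2$.
\end{Prop}
\pf The statements are not affected by a constant change of basis, so we may
suppose that $G(\tau_0)=1$. Lemma \ref{isotropic} (b) says that $A^*A=B^*B$.
Hence both equal $1/2$, and $2AA^*$ and $2BB^*$ are orthogonal projections.
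Put $M=2B^*\Theta A=-\partial G$. Inserting the two projections in the formula
for $\Delta G$, we obtain
\[
\Delta G\geq M^*M+MM^*.
\]
By Lemma \ref{variation} this gives $\Delta Y\leq0$. Let $M_0$ be the trace
free part of $M$. We also obtain
\[
\Delta h\geq\tfrac12\|M\|^2=\tfrac14|\tr M|^2+\tfrac12\|M_0\|^2
=|\nabla h|^2+\tfrac12\|M_0\|^2.
\]
Since $\partial f_\sigma=M_0$ at $\tau_0$, the last term equals
$\|\dd f_\sigma\|^2$. It is at most $1$, because $M$ has operator norm at most
$1$. \epf

Recall that a Fuchsian group is {\em of the second kind} if its limit set is
not the whole circle.

\begin{Thm}\label{growth}
\begin{itemize}
\item[(a)] There is a constant $C$ such that for all $R$
\[
\sum_{\gamma\in\Gamma,\ \|\gamma\|\leq R}\|\gamma^\sigma\|^2\leq CR^2.
\]
\item[(b)] If $\Lambda\subset\Gamma$ is of the second kind, then
$\sum_{\gamma\in\Lambda}\|\gamma^\sigma\|^2/\|\gamma\|^2<\infty$.
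\end{itemize}
\end{Thm}

The counting argument in (a) is of a type familiar from interpolation by
positive harmonic functions (\cite{BlNi07}).

\pf (a) Let $D(r)$ be the disc of radius $r$ about $i$. The function $\tr Y$
is positive and superharmonic, so its integral over $D(r)$ is at most
$\tr Y(i)\cdot\area D(r)=O(e^r)$. By (\ref{equiv}) there is a $c>0$ such that
$\tr Y\geq c\|\gamma^\sigma\|^2$ on $\gamma D(1)$. These discs overlap with
bounded multiplicity. For $\|\gamma\|\leq R$ they lie in $D(2\log R+1)$. This
proves (a).

(b) We work in the unit disc, with $0$ corresponding to $i$. Put
\[
k(z,\xi)=\frac1{1-|\xi|^2}\log\left(1+\frac{(1-|z|^2)(1-|\xi|^2)}{|z-\xi|^2}
\right)\quad(|\xi|<1),\qquad
k(z,\xi)=\frac{1-|z|^2}{|z-\xi|^2}\quad(|\xi|=1).
\]
These are a normalized Green function and the Poisson kernel. We apply the
Riesz--Herglotz representation to the positive superharmonic functions
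$w^*Yw$, and polarize. This gives a unique measure $m$ on the closed disc,
with values in positive semidefinite matrices, such that
$Y(z)=\int k(z,\xi)\,\dd m(\xi)$. It is finite, since $k(0,\xi)\geq1$. We have
$k(\gamma z,\gamma\xi)\,|\gamma'(\xi)|=k(z,\xi)$, and
$|\gamma'|\geq\|\gamma\|^{-2}$ on the closed disc. So (\ref{equiv}) and the
uniqueness of $m$ imply that for every Borel set $U$
\[
m(\gamma U)=\gamma^\sigma\left(\int_U|\gamma'|\,\dd m\right)(\gamma^\sigma)^*
\geq\|\gamma\|^{-2}\,\gamma^\sigma m(U)(\gamma^\sigma)^*.
\]
Let $U$ be a neighborhood of a boundary point outside the limit set of
$\Lambda$, so small that its translates under the image of $\Lambda$ in
$\PSL_2(\RR)$ are disjoint. Summing over $\Lambda$, we see that it suffices to
show that $m(U)$ is positive definite.

Suppose that $w^*m(U)w=0$ for some $w\neq0$. The formulas for $k$ show that
$w^*Y(z)w=O(1-|z|)$ along all radii that end in some open arc. Put
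$v=\iota_\sigma w$. Since $|w|^4\leq(w^*Gw)(w^*Yw)$, along each of these radii
\begin{equation}\label{fast}
\|v\|_z^2\geq c\,e^{d(0,z)}\qquad\text{for some }c>0.
\end{equation}
The class $v$ is orthogonal to $V$. By \cite{Fo02} \S2, there is a continuous
function $\kappa<1$ on the stratum which bounds the derivative of
$\log\|v\|^2$ with respect to hyperbolic arc length, for all such classes.
Almost every Teichm\"uller ray in the disc of $(X,\omega)$ spends an infinite
amount of time in a compact subset of the stratum (for instance by
\cite{ChEs15}). Along such a ray $\|v\|_z^2=o(e^{d(0,z)})$. This contradicts
(\ref{fast}). \epf

\begin{Cor}\label{traces}
The group $\Gamma$ has no parabolic element. For every finitely generated
subgroup $\Lambda$, the sum of $|\sigma(\tr\gamma)/\tr\gamma|^2$ over the
hyperbolic conjugacy classes of $\Lambda$ converges.
\end{Cor}
\pf If $\gamma$ is parabolic, both $\|\gamma^n\|$ and $\|(\gamma^\sigma)^n\|$
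grow linearly in $n$. The sum in Theorem \ref{growth} (a) would then be of
order at least $R^3$. This proves the first statement, which is the theorem of
\cite{HuLa06}. Since $\Gamma$ is not cocompact, it follows that $\Lambda$ is
convex cocompact and of the second kind. Each hyperbolic conjugacy class
therefore contains an element whose axis meets a fixed compact set. For these
elements $\|\gamma\|\leq C|\tr\gamma|$, and Theorem \ref{growth} (b) applies.
\epf

\begin{Cor}\label{kleinian}
Let $\Lambda\subset\Gamma$ be a subgroup such that
$\Lambda^\sigma\subset\SL_2(\CC)$ is discrete, with critical exponent
$\delta'$. Then $\delta(\Lambda)\leq\delta'/(1+\delta')\leq2/3$.
\end{Cor}
\pf Let $N$ be the number of $\gamma\in\Lambda$ with $\|\gamma\|\leq R$. By
Theorem \ref{growth} (a), at least half of them satisfy
$\|\gamma^\sigma\|^2\leq2CR^2/N$. For $s>\delta'$ this gives
$N=O((R^2/N)^s)$, that is $N=O(R^{2s/(1+s)})$. Finally $\delta'\leq2$. \epf

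Domination alone would only give $\delta(\Lambda)\leq\delta'$. The next
proposition shows that the series in Theorem \ref{growth} (b) is the right
one. Its convergence suffices to produce the Hodge-theoretic situation we
started from.

\begin{Prop}\label{converse}
Let $\Lambda$ be any Fuchsian group of the second kind, and let
$\rho:\Lambda\to\SL_2(\CC)$ be a representation with
$\sum\|\rho(\gamma)\|^2/\|\gamma\|^2<\infty$. Then $\rho$ is an isotropic flat
subbundle of a $\Lambda$-equivariant polarized complex variation of Hodge
structure of weight one on $\HH$.
\end{Prop}
\pf We may suppose that $\infty$ is not in the limit set. Then the orbit of
$i$ is bounded in $\CC$, so $\Im\gamma i$ is comparable to $\|\gamma\|^{-2}$.
Locally uniformly in $\tau$ we have $\gamma\tau-\Re\gamma i=O(\Im\gamma i)$.
Hence
\[
\Pi(\tau)=\sum_{\gamma\in\Lambda}(\gamma\tau-\Re\gamma i)\,
\rho(\gamma)^{-1}(\rho(\gamma)^{-1})^*
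\]
is holomorphic, and $(\Pi-\Pi^*)/2i$ is positive definite. Reindexing the sum
gives $\Pi(\gamma\tau)=\rho(\gamma)\Pi(\tau)\rho(\gamma)^*+b(\gamma)$, for a
cocycle $b$ with values in Hermitian matrices. Let $\gamma$ act on
$\CC^2\oplus\CC^2$ by
\[
(x,y)\mapsto\left(\rho(\gamma)x+b(\gamma)(\rho(\gamma)^*)^{-1}y,\
(\rho(\gamma)^*)^{-1}y\right).
\]
This action preserves the form $\Im(y^*x)$ of signature $(2,2)$. The planes
$\{(\Pi(\tau)y,y)\}$ are positive, holomorphic in $\tau$ and equivariant. The
subspace $\CC^2\oplus0$ is isotropic, and $\Lambda$ acts on it by $\rho$. \epf

\section{Real conjugates}\label{real}

Now let $\sigma$ be real, and put $\HH^\sigma=\{z\in\CC:\sigma(a)\Im z>0\}$.
The Hodge norm is a Euclidean structure on the real plane
$\iota_\sigma(\RR^2)$. So there are exactly two lines in $V_\sigma$ which are
orthogonal to their complex conjugates, and they are conjugate to each other.
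We define $f_\sigma(\tau)$ to be the point $z\in\HH^\sigma$ such that
$\iota_\sigma(z,1)$ spans one of these lines. The map $f_\sigma$ is smooth,
and $f_\sigma(\gamma\tau)=\gamma^\sigma f_\sigma(\tau)$. We measure
$\partial f_\sigma$ and $\bar\partial f_\sigma$ in the hyperbolic metrics, so
that $|\partial f|=1$ for a holomorphic isometry $f$.

\begin{Thm}\label{approx}
We have $|\partial f_\sigma|+|\bar\partial f_\sigma|\leq1$ and
$|\bar\partial f_\sigma|<1/2$. Moreover,
\[
\Delta h\geq|\nabla h|^2+2|\bar\partial f_\sigma|^2.
\]
\end{Thm}
\pf We compute at a point $\tau_0$. Let $e$ be a multiple of
$\iota_\sigma(f_\sigma(\tau_0),1)$ of Hodge norm one. We use the basis
$e,\bar e$ of $V_\sigma$, for which $G(\tau_0)=1$. Write $e=(x_1,\bar x_2)$
with $x_1,x_2\in E$. Then $\bar e=(x_2,\bar x_1)$, and
$0=\langle e,\bar e\rangle=2\langle x_1,x_2\rangle$. Put $p=|x_1|^2$ and
$q=|x_2|^2$. We have $p+q=1$, and $p-q=Q(e)>0$ by Lemma \ref{isotropic} (c).

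The bilinear form $\beta(x,x')=\langle\Theta x,\bar x'\rangle$ on $E$ is
symmetric, because the spaces $E_\tau$ are Lagrangian. In particular
$|\Theta^*\bar x|=|\Theta x|$. Define numbers $b_{jk}$ of modulus at most one by
\[
\beta(x_1,x_1)=p\,b_{11},\qquad\beta(x_1,x_2)=\sqrt{pq}\;b_{12},\qquad
\beta(x_2,x_2)=q\,b_{22},
\]
with $b_{12}=b_{22}=0$ if $q=0$. Lemma \ref{variation} and Bessel's inequality
give
\[
\partial G=-2\begin{pmatrix}\sqrt{pq}\;b_{12}&q\,b_{22}\\
p\,b_{11}&\sqrt{pq}\;b_{12}\end{pmatrix},
\]
\[
\tr\Delta G=4\left(|\Theta x_1|^2+|\Theta x_2|^2\right)\geq
4\left(p|b_{11}|^2+q|b_{22}|^2+|b_{12}|^2\right).
\]
It follows that $|\nabla h|^2=4pq|b_{12}|^2$ and
\begin{equation}\label{laplace}
\Delta h\geq2pq\left(|b_{11}|^2+|b_{22}|^2\right)+(2-4pq)|b_{12}|^2
\geq2q^2|b_{22}|^2+|\nabla h|^2.
\end{equation}
Here we used that $q\leq p$ and $4pq\leq1$.

The lines spanned by $e+u\bar e$ with $|u|<1$ identify $\HH^\sigma$
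holomorphically with the unit disc. In this coordinate $f_\sigma(\tau)$ is the
solution $u$ of $\langle e+u\bar e,\,\bar e+\bar ue\rangle_\tau=0$. By the
formula for $\partial G$,
\[
u=-\tfrac12\langle e,\bar e\rangle_\tau+O(|\zeta|^2)
=p\,b_{11}\,\zeta+q\,\ol{b_{22}}\,\bar\zeta+O(|\zeta|^2).
\]
So $|\partial f_\sigma|=p|b_{11}|$ and $|\bar\partial f_\sigma|=q|b_{22}|$.
Together with (\ref{laplace}) this proves the theorem. \epf

We treat the two kinds of embeddings together by putting
$D(f)=2|\bar\partial f|^2$ if $\sigma$ is real, and $D(f)=\|\dd f\|^2$ if it
is not. The passage from a differential inequality to the following integral
inequality is the one used for stable minimal surfaces (\cite{FCS80}).

\begin{Cor}\label{stable}
Let $\sigma$ be any embedding of $K$ and $\Lambda$ any subgroup of $\Gamma$.
For every compactly supported Lipschitz function $\psi$ on
$\Lambda\backslash\HH$ we have
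\[
\int D(f_\sigma)\,\psi^2\,\dd A\leq\int|\nabla\psi|^2\,\dd A.
\]
\end{Cor}
\pf The function $h$ descends to $\Lambda\backslash\HH$. By Proposition
\ref{super} and Theorem \ref{approx},
\[
\int\psi^2\left(|\nabla h|^2+D(f_\sigma)\right)\leq\int\psi^2\Delta h
=-2\int\psi\,\nabla\psi\cdot\nabla h\leq\int\psi^2|\nabla h|^2+\int|\nabla\psi|^2.
\]
\epf

The bound $|\bar\partial f_\sigma|<1/2$ has a topological consequence. Let
$\sigma$ be real. Let $\Lambda\subset\Gamma$ be non-elementary and convex
cocompact, with convex core $\Sigma$. Let $c_j$ be the boundary geodesics of
$\Sigma$, of lengths $\ell_j$, and let $\gamma_j\in\Lambda$ represent them.
Suppose that the $\gamma_j^\sigma$ are hyperbolic, with translation lengths
$\ell_j^\sigma$. The {\em Toledo number} is
$\Tol_\sigma(\Lambda)=\int_\Sigma F^*\dd A$. Here $F$ is any smooth
equivariant map from the convex hull of the limit set to $\HH^\sigma$ which
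sends the axis of $\gamma_j$ to that of $\gamma_j^\sigma$.

\begin{Prop}\label{toledo}
We have
$\Tol_\sigma(\Lambda)\geq-\frac14\area(\Sigma)
-\sum_j\sqrt{\ell_j^2-(\ell_j^\sigma)^2}$.
\end{Prop}
\pf In Fermi coordinates about the axis of $\gamma_j^\sigma$ the metric is
$\cosh^2y\,\dd x^2+\dd y^2$. For the right choice of sign,
$\alpha_j=\pm\sinh y\,\dd x$ is a $\gamma_j^\sigma$-invariant primitive of the
area form which vanishes on the axis. Any two equivariant maps are joined by
an equivariant geodesic homotopy. So Stokes' Theorem shows that
\[
\int_\Sigma F^*\dd A-\sum_j\int_{c_j}F^*\alpha_j
\]
takes the same value $\Tol_\sigma(\Lambda)$ for all equivariant maps $F$. Take
$F=f_\sigma$. Its Jacobian $|\partial f_\sigma|^2-|\bar\partial f_\sigma|^2$
is at least $-1/4$. The curve $f_\sigma(c_j)$ has length at most $\ell_j$, and
along it $|\int\dd x|=\ell_j^\sigma$. As the vector $(1,\sinh y)$ has length
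$\cosh y$, we find
\[
\left((\ell_j^\sigma)^2+\Big(\int_{c_j}f_\sigma^*\alpha_j\Big)^2\right)^{1/2}
\leq\int\cosh y\,|\dd x|\leq\ell_j.
\]
The proposition follows. \epf

\section{Subgroups of lattices}\label{lattices}

\begin{Thm}\label{gap}
Let $K$ be a real number field and $\Gamma_0\subset\SL_2(K)$ a lattice in
$\SL_2(\RR)$. Suppose that there are subgroups $\Lambda_n\subset\Gamma_0$ with
$\delta(\Lambda_n)\to1$, each of which is contained in a Veech group with
trace field $K$. Then $\Gamma_0$ has a modular embedding.
\end{Thm}

No bound on the genus of the corresponding translation surfaces is assumed.

\pf By Lemma \ref{normalize} we may suppose that these surfaces are
normalized. Fix an embedding $\sigma$, and let $f_n$ be the map $f_\sigma$ of
the $n$th surface. After passing to a subsequence, all $f_n$ have the same
target $W$. It is a half plane if $\sigma$ is real, and $\HH^3$ otherwise. We
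replace all groups by their images in $\PSL_2$.

Let $\cFF$ consist of the $1$-Lipschitz maps $\HH\to W$, together with the
constant maps to the boundary of $W$. It is compact for locally uniform
convergence in the ball model of $\ol W$. The group $\Gamma_0$ acts on $\cFF$
by $(\gamma f)(\tau)=\gamma^\sigma f(\gamma^{-1}\tau)$, and $\Lambda_n$ fixes
$f_n$. For a disc $U\subset\HH$ put $e_U(f)=\int_UD(f)\,\dd A$, with $e_U=0$
on constant maps. This function is bounded and lower semicontinuous on $\cFF$.

We first construct a $\Gamma_0$-invariant probability measure $\nu$ on $\cFF$
such that $\int e_U\,\dd\nu=0$ for all $U$. For $\delta(\Lambda)\geq1/2$ the
bottom of the spectrum of $\Lambda\backslash\HH$ is
$\delta(\Lambda)(1-\delta(\Lambda))$ (\cite{Su87}). So there are compactly
supported Lipschitz functions $\psi_n$ on $\Lambda_n\backslash\HH$ with
\[
\int\psi_n^2=\area(\Gamma_0\backslash\HH),\qquad\int|\nabla\psi_n|^2\to0.
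\]
Corollary \ref{stable} gives $\int D(f_n)\psi_n^2\to0$. Define
$\Psi_n:\HH\to\ell^2(\Lambda_n\backslash\Gamma_0)$ by
$\Psi_n(\tau)(\gamma)=\psi_n(\gamma\tau)$. The functions $\|\Psi_n\|$ descend
to $\Gamma_0\backslash\HH$. They tend to $1$ in $L^2$, because the Laplacian
of $\Gamma_0\backslash\HH$ has a spectral gap. For every disc $U$ we have
$\int_U\|\nabla\Psi_n\|^2\to0$. Let $\xi_n$ be the mean of $\Psi_n$ over a
fixed disc. The Poincar\'e inequality shows that
$\int_U\|\Psi_n-\xi_n\|^2\to0$ for every $U$. It follows that $\|\xi_n\|\to1$.
Since $\Psi_n$ is equivariant, it also follows that the $\xi_n$ are
asymptotically invariant under each element of $\Gamma_0$.

Let $\nu_n$ be the sum, over $\gamma\in\Lambda_n\backslash\Gamma_0$, of the
point masses of weight $\xi_n(\gamma)^2$ at $\gamma^{-1}f_n$. Every weak limit
$\nu$ of the $\nu_n$ is an invariant probability measure. Since
$D(f_n)\leq1$,
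\[
\int e_U\,\dd\nu_n\leq
2\int_U\sum_\gamma\psi_n(\gamma\tau)^2D(f_n)(\gamma\tau)\,\dd A
+2\int_U\|\Psi_n-\xi_n\|^2\,\dd A\longrightarrow0.
\]
By semicontinuity $\int e_U\,\dd\nu=0$, as required.

Next we show that $\nu$ gives no mass to constant maps. Otherwise
$\Gamma_0^\sigma$ preserves a finite measure on $\ol W$. It then has a finite
orbit on the boundary or a fixed point in $W$. The first case is impossible,
since $\Gamma_0^\sigma$ is Zariski dense in $\SL_2$. In the second case
$\Gamma_0^\sigma$ is abelian if $\sigma$ is real, and has real traces if
$\sigma$ is not real. This contradicts Zariski density and (\ref{standard}),
respectively.

If $\sigma$ is not real, then $\nu$-almost every map is constant. So $\sigma$
is real, and $\nu$-almost every map is holomorphic and non-constant. For two
such maps $f,g$ put
\[
P=\log\frac{|f-\bar g|^2}{4\Im f\Im g}=2\log\cosh\frac{d(f,g)}2.
\]
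Then $|\nabla P|\leq2$, and
\[
\frac{\partial^2P}{\partial\tau\partial\bar\tau}
=\frac{|f'|^2}{4(\Im f)^2}+\frac{|g'|^2}{4(\Im g)^2}
+2\Re\frac{f'\,\ol{g'}}{(f-\bar g)^2}
\geq(1-e^{-P})\left(\frac{|f'|^2}{4(\Im f)^2}+\frac{|g'|^2}{4(\Im g)^2}\right).
\]
The average of $\nabla P$ with respect to $\nu\times\nu$ is a bounded vector
field on $\Gamma_0\backslash\HH$ with non-negative divergence. On a complete
surface of finite area such a divergence vanishes, as one sees by integrating
against cut-off functions. Hence $f=g$ for almost every pair. So $\nu$ is a
point mass, and its atom is a $\Gamma_0$-equivariant holomorphic map. \epf

\section{Groups that are not contained in a Veech group}\label{examples}

Put $S=\left(\begin{smallm```
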